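\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\De}{\mathscr{D}}
\newcommand{\Le}{\mathscr{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rea}{Re}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rq}[Th]{Remark}
\numberwithin{equation}{section}

\title{Global controllability of the 3-D Navier--Stokes and Euler equations\\ with one scalar control}
\author{Claude}
\date{Autonomous unpublished manuscript}

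\begin{document}
\maketitle

\begin{abstract}
We prove that a force with two vanishing components, supported in an arbitrary open set, can steer the three-dimensional Navier--Stokes equations on the torus from any state to any trajectory with the same horizontal momentum, in any time. For the Euler equations it connects any two smooth states with the same horizontal momentum. In a bounded domain with the no-slip condition, we obtain local exact controllability to all trajectories. If the domain is not a solid of revolution with vertical axis, every trajectory that can be reached with three components can be reached with one.

The proofs follow the fictitious control method. The two fictitious components are removed exactly, with no smallness assumption, by means of oscillating return trajectories.
\end{abstract}

\section{Main results and outline of proof}

\subsection{Control systems}

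Let $\Omega$ be either the torus $\TT^3=\RR^3/\mathbb Z^3$ or a smooth bounded connected open subset of $\RR^3$. Let $\omega\subset\Omega$ be any non-empty open set, and let $T>0$, $\nu\geq0$. We consider the system
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu+\dv(u\otimes u)-\nu\Delta u+\nabla p&=f&&\text{in }(0,T)\times\Omega,\\
\dv u&=0&&\text{in }(0,T)\times\Omega,\\
u&=0&&\text{on }(0,T)\times\partial\Omega.
\end{aligned}\right.
\end{equation}
On the torus the last line is void and $p$ is periodic. The case $\nu=0$ is considered on the torus only. Our aim is to control \eqref{NS} with a force that is always vertical:
\begin{equation}\label{One}
f=h\,e_3,\qquad h\in C_c^\infty((0,T)\times\omega).
\end{equation}

Let $V$ be the space of divergence-free $H^1$ fields that vanish on $\partial\Omega$. For $\nu>0$, a \emph{strong solution} is a solution in $C([0,T];V)\cap L^2(0,T;H^2)$. Strong solutions are unique, they are stable under small changes of $(u(0),f)$ in $V\times L^2$, and they are smooth on $(0,T]\times\overline\Omega$ when $f$ is smooth (see \cite{Sohr,Temam}). A \emph{free trajectory} is a strong solution with $f=0$.

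Let $\Pi$ be the orthogonal projection of $\RR^3$ onto the horizontal plane. On the torus,
\begin{equation}\label{Momentum}
\frac{d}{dt}\int u\,dx=\int f\,dx,
\end{equation}
so that no force of the form \eqref{One} can change $\Pi\int u\,dx$. Our first two theorems are global, and say that this is the only obstruction.

\begin{Th}\label{ThNS}
Let $\Omega=\TT^3$ and $\nu>0$. Let $\hat u$ be a free trajectory on $[0,T]$, and let $u_0\in V$ satisfy $\Pi\int u_0=\Pi\int\hat u(0)$. Then there exists $h$ such that \eqref{NS}--\eqref{One} has a strong solution with
$$u(0)=u_0,\qquad u(T)=\hat u(T).$$
\end{Th}

\begin{Th}\label{ThEuler}
Let $\Omega=\TT^3$ and $\nu=0$. Let $u_0,u_T$ be smooth divergence-free fields with $\Pi\int u_0=\Pi\int u_T$. Then there exists $h$ such that \eqref{NS}--\eqref{One} has a smooth solution with $u(0)=u_0$ and $u(T)=u_T$.
\end{Th}

The third theorem deals with the no-slip condition.

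\begin{Th}\label{ThDomain}
Let $\Omega$ be a bounded domain and $\nu>0$.
\begin{enumerate}
\item[(i)] For every free trajectory $\hat u$ on $[0,T]$ there exists $\eta>0$ with the following property. If $u_0\in V$ and $\|u_0-\hat u(0)\|_{H^1}\leq\eta$, there exists $h$ such that \eqref{NS}--\eqref{One} has a strong solution with $u(0)=u_0$ and $u(T)=\hat u(T)$.
\item[(ii)] Suppose that $\Omega$ is not a solid of revolution with vertical axis. Let $u$ be any strong solution of \eqref{NS} whose force $f\in L^2((0,T)\times\Omega)^3$ vanishes outside $\omega$ and for $t$ close to $T$. Then there exists $h$ such that \eqref{NS}--\eqref{One} has a strong solution $\tilde u$ with $\tilde u(0)=u(0)$ and $\tilde u(T)=u(T)$.
\end{enumerate}
\end{Th}

All three results rest on one local statement. We write
$$\De(u):=\partial_tu+\dv(u\otimes u)-\nu\Delta u,\qquad r(x):=(-x_2,x_1,0).$$
A \emph{box} is a product of bounded intervals. Let $I$ be a bounded open interval and $Q\subset\RR^3$ an open box.

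\begin{Def}
A force $f\in C_c^\infty(I\times Q)^3$ is \emph{balanced} if
$$\Pi\int_Qf(t,x)\,dx=0\quad\forall t\in I,\qquad\int_I\int_Q r\cdot f\,dx\,dt=0.$$
The last integral is called the \emph{total torque} of $f$.
\end{Def}

\begin{Th}\label{ThReduction}
Let $\nu\geq0$, let $u\in C^\infty(I\times Q)^3$ be divergence-free, and let $f\in C_c^\infty(I\times Q)^3$. There exist smooth $w,q,h$, compactly supported in $I\times Q$, such that
\begin{equation}\label{Reduction}
\De(u+w)-\De(u)+\nabla q=h\,e_3-f,\qquad\dv w=0,
\end{equation}
if and only if $f$ is balanced.
\end{Th}

Thus, if $(u,p)$ solves \eqref{NS} with a force $f+f'$, where $f$ is balanced, then $(u+w,p+q)$ solves it with the force $he_3+f'$. The two solutions agree outside a compact subset of $I\times Q$. In particular they have the same initial, final and boundary values.

\subsection{Related results}

With three components, local exact controllability to trajectories is well understood, see \cite{FCGIP04}. Global results come from Coron's return method \cite{Coron92}. They were obtained for the Euler equations by Coron \cite{Coron96} and Glass \cite{Glass}. For the Navier--Stokes equations they were obtained by Coron and Fursikov \cite{CF} on closed surfaces, by Fursikov and Imanuvilov \cite{FI99} on the three-dimensional torus, and by Coron, Marbach and Sueur \cite{CMS} under Navier boundary conditions.

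With one vanishing component, local results were proved in \cite{FCGIP06} when $\omega$ reaches the boundary. Local null controllability from an arbitrary $\omega$ is due to Coron and Guerrero \cite{CG} on the two-dimensional torus, and to Carre\~no and Guerrero \cite{CaG} in bounded domains. With two vanishing components the linear theory breaks down: Lions and Zuazua \cite{LZ} showed that the Stokes system can fail to be approximately controllable.

The closest earlier work is that of Coron and Lissy \cite{CL}. They proved \emph{local null} controllability of \eqref{NS} in a bounded domain with a vertical force, by solving the linearised system algebraically around a return trajectory. For large data, Nersesyan \cite{Ner} obtained approximate controllability on $\TT^3$ with two vanishing components, but with controls that act on the whole torus. Global approximate results for planar Boussinesq flows controlled through the temperature can be found in \cite{NR,Rissel}.

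Nersesyan and Rissel \cite[Section 1.5]{NR} record as an open problem the global exact null controllability in a fixed time with few components, even in periodic domains. Theorem \ref{ThNS} with $\hat u=0$ solves this problem on $\TT^3$, with a single component. Theorem \ref{ThDomain} extends the controllability property of \cite{CL} from the rest state to all trajectories. To our knowledge, Theorems \ref{ThEuler}, \ref{ThDomain} and \ref{ThReduction} are new as well.

\subsection{The fictitious control method}

We follow the scheme used by Zhang \cite{Zhang} for wave equations with a degenerate coupling, which builds on \cite{Coron92,CL,ACO}. One first solves the control problem with too many controls. The extra ones are then removed by a correction that is local, and hence leaves the initial and final states unchanged. When the coupling is degenerate, this correction is made possible by return trajectories supported in the control region.

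In \cite{Zhang} the correction comes from Gromov's inversion theorem \cite{Gromov}, which removes small controls, and a scaling makes the result global. Here the fictitious controls are large, and no scaling makes them small at fixed viscosity. We therefore replace the single return trajectory by a sequence of oscillating ones, and we only ask for algebraic solvability at high frequency. The proof has three steps:
\begin{enumerate}
\item Solve the control problem with a smooth force that has three components.
\item Make sure that this force is balanced. This does not follow from the results quoted above.
\item Remove two components with Theorem \ref{ThReduction}.
\end{enumerate}

Several classical ideas enter the third step. Producing a stress by oscillations goes back to Nash \cite{Nash54} and, for fluids, to De Lellis and Sz\'ekelyhidi \cite{DLS}. Absorbing the slowly varying errors to high order is in the spirit of K\"all\'en \cite{Kallen}, and the use of smoothing is that of \cite{Nash56}. A recent smooth existence theorem for the underdetermined system studied by Nash is \cite{OA}; we do not use it.

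Section \ref{SecRed} proves Theorem \ref{ThReduction}. Section \ref{SecLoc} proves a local result with balanced forces, which gives Theorem \ref{ThDomain}(i). Section \ref{SecTorus} contains the proofs of Theorems \ref{ThNS} and \ref{ThEuler}, and Section \ref{SecWall} that of Theorem \ref{ThDomain}(ii). Section \ref{SecQ} lists some remaining questions. From Section \ref{SecLoc} on, $Q$ denotes an open cube whose closure lies in $\omega$. On the torus we identify it with a small cube of $\RR^3$ centred at the origin.

\section{From three controls to one}\label{SecRed}

Let us first describe the mechanism. For any function $a$, the field
\begin{equation}\label{Poloidal}
\curl\curl(ae_3)=\nabla\partial_3a-(\Delta a)\,e_3
\end{equation}
is divergence-free, and is the sum of a gradient and a vertical field. Its time derivative can therefore be absorbed by the pressure and the control, however large it is. If $a$ has compact support, we get a perturbation that goes from $0$ to $0$. For the Stokes system it is of no use, because it carries no vertical vorticity. For the nonlinear system, a rapidly oscillating field $w$ of this form produces a mean stress $w\otimes w$, which we use to cancel the fictitious force. What remains is oscillatory, and can be removed by a differential operator.

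\subsection{Forces and stresses}

Let $\K$ be the span of $e_1,e_2,r$. It is invariant under translations. We write $F\perp\K$ if $\int F\cdot K\,dx=0$ for all $K\in\K$ and at all times. Among compactly supported fields, this holds for vertical fields, for fields of the form $\curl\curl B$, and for the divergence of a symmetric matrix field. The last case includes gradients, and Laplacians of divergence-free fields.

\begin{Lm}\label{LmStress}
Fix a closed box $Q'\subset Q$ with non-empty interior. There are linear maps that associate to each $F\in C_c^\infty(Q)^3$ with $F\perp\K$ a symmetric matrix field $S$ and a function $\kappa$ such that
$$F=\dv S+\kappa e_3,\qquad\|S\|_{C^n}\leq C_n\|F\|_{C^{n+1}},\qquad\|\kappa\|_{C^n}\leq C_n\|F\|_{C^{n+2}}\quad\forall n.$$
They are supported in every closed box that contains $Q'$ and $\supp F$.
\end{Lm}

\begin{proof}
Let $\gamma_i$ be a smooth function of integral $1$ supported in the $i$-th side of $Q'$, and set $E_ig=\gamma_i(x_i)\int g\,dx_i$. If $\int g\,dx=0$, then
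$$g=(1-E_1)g+(1-E_2)E_1g+(1-E_3)E_2E_1g.$$
The $i$-th term has zero integral in $x_i$. Let $(\mathcal Rg)_i$ be its compactly supported primitive in $x_i$. Then $\dv\mathcal Rg=g$, and $\mathcal R$ is bounded on $C^n$ and has the required support property.

Set $G_i=\mathcal RF_i$ for $i=1,2$. Since $\int(G_{12}-G_{21})=\int r\cdot F=0$, we may define $X=\mathcal R(G_{12}-G_{21})$. Take as the first two rows of $S$
$$G_1+(\partial_2X_1,\,-\partial_1X_1-\partial_3X_3,\,\partial_2X_3),\qquad G_2+(\partial_2X_2,\,-\partial_1X_2,\,0).$$
Their divergences are $F_1$ and $F_2$, and $S_{12}=S_{21}$. Complete $S$ by symmetry with $S_{33}=0$, and set $\kappa=F_3-(\dv S)_3$.
\end{proof}

\subsection{Algebraic solvability at high frequency}

For $\lambda\geq1$ and $M>0$, we write $G=O_\lambda(M)$ when
$$|\partial_t^m\partial_x^\alpha G|\leq C_{m,\alpha}\,M\lambda^{5m+|\alpha|}\qquad\forall m,\alpha.$$
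We call $5m+|\alpha|$ the \emph{weight} of the derivative. In this subsection and the next, $N$ is a given integer and
$$\mu=\lambda^{9/10},\qquad v=O_\mu(\mu),\qquad\Le w:=\partial_tw+\dv(v\otimes w+w\otimes v)-\nu\Delta w,$$
where $v$ is a real vector field. A \emph{phase} is a function
$$\psi=\lambda\,\xi\cdot x+\lambda^5\sigma t,\qquad\xi\neq0,\quad\sigma\neq0.$$
Note that $e^{i\psi}O_\mu(M)=O_\lambda(M)$. The constants in the conclusions depend on $N$, on $\nu$, on the finitely many pairs $(\xi,\sigma)$ that are used, and on the constants in the hypotheses. They do not depend on $\lambda$, or on the sizes $M$ and $\delta$.

\begin{Lm}[Algebraic solvability]\label{LmAlg}
Let $\psi$ be a phase and $G=O_\mu(M)$ a complex vector field. There exist $B$ and $q$, given by linear differential operators applied to $G$, such that $w=\curl\curl B$ satisfies
$$w=e^{i\psi}O_\mu(M\lambda^{-5}),\qquad q=e^{i\psi}O_\mu(M\lambda^{-1}),\qquad\Le w+\nabla q=e^{i\psi}\big(G+O_\mu(M\lambda^{-N})\big).$$
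In particular $B$ and $q$ are supported in $\supp G$.
\end{Lm}

\begin{proof}
Take first $B=e^{i\psi}G/(i\sigma|\xi|^2\lambda^7)$ and $q=-\partial_t\dv B$. These have the announced sizes. As $\curl\curl=\nabla\dv-\Delta$,
$$\partial_tw+\nabla q=-\partial_t\Delta B=e^{i\psi}\big(G+O_\mu(M\mu/\lambda)\big).$$
The other terms of $\Le w$ are $e^{i\psi}O_\mu(M\lambda^{-3})$. So the remainder has the same form as the source, and is smaller by a factor $\mu/\lambda=\lambda^{-1/10}$. We apply the same formulae to the opposite of the remainder, and stop after $10N$ steps.
\end{proof}

\subsection{Return trajectories}

The six unit vectors $(e_i\pm e_j)/\sqrt2$, $i<j$, have tensor squares that form a basis of the symmetric matrices and add up to $2\,\mathrm{Id}$. Rotating them, we get unit vectors $b_1,\dots,b_6$, none of which is horizontal or vertical, and linear forms $L_i$ such that
\begin{equation}\label{Basis}
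\sum_ib_i\otimes b_i=2\,\mathrm{Id},\qquad S=\sum_iL_i(S)\,b_i\otimes b_i\quad\text{for all symmetric }S.
\end{equation}

\begin{Lm}[Elementary trajectories]\label{LmWave}
Let $b$ be one of the $b_i$, and let $\psi$ be a phase with $\xi$ parallel to $e_3-(b\cdot e_3)b$. For every real function $\alpha=O_\mu(M)$ there exist $B,q,h$, supported in $\supp\alpha$, such that $W=\curl\curl B$ satisfies
$$W=e^{i\psi}\big(\alpha b+O_\mu(M\mu/\lambda)\big),\qquad q,h=O_\lambda(M\lambda^5),\qquad\Le W+\nabla q-he_3=O_\lambda(M\lambda^{-N}).$$
\end{Lm}

\begin{proof}
The projection of $e_3$ onto $\xi^\perp$ is $(b\cdot e_3)b$. Hence, by \eqref{Poloidal}, the choice $a=e^{i\psi}\alpha/((b\cdot e_3)|\xi|^2\lambda^2)$ gives
$$W_0:=\curl\curl(ae_3)=e^{i\psi}\big(\alpha b+O_\mu(M\mu/\lambda)\big).$$
With $q_0=-\partial_t\partial_3a$ and $h=-\partial_t\Delta a$, we have exactly $\partial_tW_0+\nabla q_0=he_3$. The other terms of $\Le W_0$ are $e^{i\psi}O_\mu(M\lambda^2)$. Lemma \ref{LmAlg}, with $N+2$ in place of $N$, cancels them up to the stated error by a correction of the form $e^{i\psi}O_\mu(M\lambda^{-3})$.
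\end{proof}

We now add up elementary trajectories so as to cancel a given stress.

\begin{Prop}\label{PropStep}
Let $0<\delta\leq\lambda$. Let $S=O_\mu(\delta)$ be a real symmetric matrix field supported in a closed box $\B$ of space-time. There exist real $B,q,h$, supported in the box obtained by enlarging $\B$ by $1/\mu$ on each side, such that $w=\curl\curl B$ satisfies
$$w=O_\lambda(\delta^{1/2}),\qquad q,h=O_\lambda(\delta^{1/2}\lambda^5),$$
\begin{equation}\label{StepError}
\Le w+\dv(w\otimes w+S)+\nabla q-he_3=O_\lambda\big(\delta^{3/2}\lambda^{-3}+\lambda^{-N}\big).
\end{equation}
\end{Prop}

\begin{proof}
Let $n=10(N+2)$ and $\delta_j=\delta(\mu/\lambda)^{j-1}$. Let $\B_j$ be $\B$ enlarged by $(j-1)/(n\mu)$. For $1\leq j\leq n$, choose a cut-off function $\chi_j=O_\mu(1)$, equal to $1$ on $\B_j$ and supported in $\B_{j+1}$. We use Lemmas \ref{LmAlg} and \ref{LmWave} with $N+2$ in place of $N$.

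We define by induction real symmetric fields $S_j=O_\mu(\delta_j)$ supported in $\B_j$, starting from $S_1=S$. Given $S_j$, take a constant $c_j$ so large that $c_j\delta_j-2L_i(S_j)\geq\delta_j$ for all $i$, and set
$$\alpha_{ji}=\chi_j\big(c_j\delta_j-2L_i(S_j)\big)^{1/2}=O_\mu(\delta_j^{1/2}).$$
By \eqref{Basis},
\begin{equation}\label{Amplitudes}
\frac12\sum_i\alpha_{ji}^2\,b_i\otimes b_i=c_j\delta_j\chi_j^2\,\mathrm{Id}-S_j.
\end{equation}
For $m=6(j-1)+i$, let $W_m$ be given by Lemma \ref{LmWave} with amplitude $\alpha_{ji}$, vector $b_i$, and a phase $\psi_m$ such that $|\xi_m|=\sigma_m=m$. Set
$$S_{j+1}=S_j+\frac12\sum_{m=6j-5}^{6j}\Rea\big(W_m\otimes\overline{W_m}\big)-c_j\delta_j\chi_j^2\,\mathrm{Id}.$$
The exponentials cancel in each product. By \eqref{Amplitudes}, $S_{j+1}=O_\mu(\delta_{j+1})$, and it is real, symmetric and supported in $\B_{j+1}$.

Let $W=\sum_m\Rea W_m$. Summing over $j$, we find
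$$W\otimes W+S=\Big(\sum_jc_j\delta_j\chi_j^2\Big)\mathrm{Id}+S_{n+1}+R.$$
Here $R$ is the real part of a finite sum of terms $e^{i\psi}O_\mu(\delta)$, where $\psi=\psi_m+\psi_{m'}$, or $\psi=\psi_m-\psi_{m'}$ with $m\neq m'$. All these functions are phases, thanks to the choice $|\xi_m|=\sigma_m=m$.

The divergence of the first term on the right is a gradient, which we put into the pressure. Next, $\dv S_{n+1}=O_\mu(\lambda^{-N})$ by the choice of $n$. Finally, we apply Lemma \ref{LmAlg} to each term of $-\dv R$, with $M=\delta\lambda$, and take real parts. This gives $W'=O_\lambda(\delta\lambda^{-4})$ and $q'=O_\lambda(\delta)$ such that $\Le W'+\nabla q'+\dv R=O_\lambda(\lambda^{-N})$.

Set $w=W+W'$, and add up the pressures and the controls. The only terms of \eqref{StepError} that we have not yet estimated are
$$\dv(W\otimes W'+W'\otimes W+W'\otimes W')=O_\lambda\big(\delta^{3/2}\lambda^{-3}+\delta^2\lambda^{-7}\big).$$
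As $\delta\leq\lambda$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThReduction}}

If \eqref{Reduction} holds, then $f+\partial_tw\perp\K$. Since $w$ is compactly supported and divergence-free, $\int w\,dx=0$ at all times, and $\iint r\cdot\partial_tw=0$. So $f$ is balanced.

Conversely, let $f$ be balanced. The \emph{residual} of a triple $X=(w,q,h)$ is
$$F[X]=\De(u+w)-\De(u)+\nabla q-he_3+f.$$

\medskip\noindent\emph{The initial triple.} Choose a divergence-free $\Psi\in C_c^\infty(Q)^3$ with $\int r\cdot\Psi=1$, and set
$$w_0=-\Big(\int_{-\infty}^t\int_Q r\cdot f\Big)\Psi,\qquad X_0=(w_0,0,0).$$
The total torque of $f$ vanishes, so $w_0$ has compact support. Moreover $F_0:=F[X_0]\perp\K$. Let $M_0=\max(1,\sup|F_0|)$. Choose closed boxes $\B_0\subset\mathring\B_*$ and $\B_*\subset I\times Q$, where $\B_0$ has non-empty interior and contains the supports of $f$ and $w_0$. We use Lemma \ref{LmStress} at each time, with $Q'$ equal to the spatial factor of $\B_0$. All estimates below are made on $\B_*$.

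\medskip\noindent\emph{The induction.} Let $\ell_0\geq16$ be large and $\ell_{k+1}=\ell_k^{5/4}$, so that $\ell_{k+1}\geq2\ell_k$. We construct triples $X_k=(w_k,q_k,h_k)$ with $\dv w_k=0$, and integers $0=\beta_0\leq\beta_1\leq\cdots$, such that $F_k=F[X_k]$ satisfies
\begin{equation}\label{Ind1}
F_k\perp\K,\qquad|F_k|\leq M_0\,\ell_k^{-\beta_k},
\end{equation}
and
\begin{equation}\label{Ind2}
w_{k+1}-w_k=O_{\ell_{k+1}}\big(\ell_{k+1}^{1/2-2\beta_k/5}\big),\qquad X_{k+1}-X_k=O_{\ell_{k+1}}\big(\ell_{k+1}^{6-2\beta_k/5}\big).
\end{equation}
The constants in \eqref{Ind2} will depend on $\beta_k$ and on the data, but not otherwise on $k$ or $\ell_0$.

Suppose that $X_0,\dots,X_k$ are constructed. Write
$$\beta=\beta_k,\qquad\ell=\ell_k,\qquad\lambda=\ell_{k+1},\qquad\mu=\lambda^{9/10}=\ell^{9/8},\qquad u_k=u+w_k.$$
Summing \eqref{Ind2} over the previous steps, we get
\begin{equation}\label{High}
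u_k=O_\ell(\ell^{1/2}),\qquad F_k=O_\ell(\ell^7).
\end{equation}
The constants here depend only on $\beta$ and the data, because $\beta_j\leq\beta$ for $j\leq k$. We shall show that the step can be made as soon as $\ell\geq\Lambda(\beta)$, for a suitable threshold $\Lambda(\beta)$. Our first requirement on the threshold is that $|u_k|\leq\mu$.

Take a kernel in $C_c^\infty((-1,1)^4)$, of integral $1$, whose moments of orders $1$ to $J$ vanish. The integer $J=J(\beta)$ is chosen below. Rescale the kernel by $\mu^{-5}$ in time and $\mu^{-1}$ in space, and let $v$ and $\tilde F$ be the convolutions of $u_k$ and $F_k$ with it. Then
$$v=O_\mu(\mu),\qquad\tilde F=O_\mu(\ell^{-\beta}),\qquad\tilde F\perp\K.$$
The constants in these bounds depend only on the kernel and on $M_0$, and not on those of \eqref{High}. Lemma \ref{LmStress} gives $\tilde F=\dv S+\kappa e_3$, with
$$S=O_\mu(\delta),\qquad\kappa=O_\mu(\lambda\delta),\qquad\delta:=\lambda^{1-4\beta/5}.$$
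Let $(w,q,h)$ be given by Proposition \ref{PropStep} with $N=\beta+2$, and set $X_{k+1}=X_k+(w,q,h+\kappa)$. Then \eqref{Ind2} holds, with constants that depend only on $\beta$ and the data.

The new residual $F_{k+1}$ is the sum of the left-hand side of \eqref{StepError} and of
\begin{equation}\label{Moll}
F_k-\tilde F+\dv\big((u_k-v)\otimes w+w\otimes(u_k-v)\big).
\end{equation}
The first part is bounded by $C(\beta)\lambda^{-\beta-3/2}$. By Taylor's formula and \eqref{High}, the second part is bounded by $C(\beta,J)\lambda^7(\ell/\mu)^J$. As $\ell/\mu=\lambda^{-1/10}$, we take $J=10(\beta+9)$. For $\Lambda(\beta)$ large enough, we obtain
$$|F_{k+1}|\leq\lambda^{-\beta-1}.$$
Also $F_{k+1}\perp\K$, because $w$ is a double curl. So \eqref{Ind1} holds at rank $k+1$ with either of the choices $\beta_{k+1}=\beta$ and $\beta_{k+1}=\beta+1$.

We increase $\Lambda(\beta)$ once more, so that it exceeds the constants in \eqref{Ind2} for all derivatives of weight at most $\beta$. We start with $\ell_0\geq\Lambda(0)$. We then take $\beta_{k+1}=\beta_k+1$ if $\ell_{k+1}\geq\Lambda(\beta_k+1)$, and $\beta_{k+1}=\beta_k$ otherwise. In this way $\ell_k\geq\Lambda(\beta_k)$ at every step, and $\beta_k\to\infty$.

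\medskip\noindent\emph{Convergence.} Step $k$ enlarges the box that contains the supports by at most $2\ell_k^{-9/8}$ on each side. For $\ell_0$ large, all the supports therefore stay in a fixed box interior to $\B_*$, on which the convolutions are defined. As soon as $\beta_k\geq n$, the derivatives of weight $n$ of $X_{k+1}-X_k$ are bounded by $\ell_{k+1}^{n+7-2\beta_k/5}$. This is summable, so $X_k$ converges in $C^\infty$. By \eqref{Ind1} the residual of the limit is zero, which is \eqref{Reduction}. \qed

\section{Local controllability to trajectories}\label{SecLoc}

In this section $\nu>0$, $\Omega$ is the torus or a bounded domain, and $\hat u$ is a free trajectory. The fictitious control will be the divergence of a symmetric matrix field, and is therefore balanced.

\begin{Prop}\label{PropLoc}
There exists $\eta>0$ with the following property. Let $u_0\in V$ satisfy $\|u_0-\hat u(0)\|_{H^1}\leq\eta$ and, on the torus, $\int u_0=\int\hat u(0)$. Then there is a symmetric matrix field $S\in C_c^\infty((0,T)\times Q)$ such that \eqref{NS} with $f=\dv S$ has a strong solution with $u(0)=u_0$ and $u(t)=\hat u(t)$ for $t$ close to $T$.
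\end{Prop}

Theorem \ref{ThDomain}(i) follows from this proposition and Theorem \ref{ThReduction}.

Let $H$ be the space of divergence-free $L^2$ fields that are tangent to $\partial\Omega$ or, on the torus, that have zero mean. Let $P$ be the orthogonal projection onto $H$, and $A=-P\Delta$ the Stokes operator. With $D\varphi=\frac12(\nabla\varphi+\nabla\varphi^T)$, the linearised system and its adjoint are
\begin{align}
\partial_tz+\nu Az+P\dv(\hat u\otimes z+z\otimes\hat u)&=P\dv S,\label{Lin}\\
-\partial_t\varphi+\nu A\varphi&=2P\big((D\varphi)\hat u\big).\label{Adj}
\end{align}
Their solutions satisfy $\frac d{dt}\int z\cdot\varphi=-\int S:D\varphi$. We only use them on $[T/4,T]$, where $\hat u$ is smooth.

\subsection{Observing the symmetric gradient}

Fix an open cube $Q_0$ whose closure lies in $Q$. The next lemma is related to Guerrero's estimate \cite{Guerrero}, in which the curl of a solution of the Stokes system is observed.

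\begin{Lm}\label{LmObs}
There exists $C>0$ such that, for every interval $J=[t_0,t_0+\tau]\subset[T/4,T]$ with $\tau\leq1$ and every smooth solution of \eqref{Adj} on $J$,
$$\|\varphi(t_0)\|_{L^2}\leq e^{C/\tau^8}\|D\varphi\|_{L^2(J;H^1(Q_0))}.$$
\end{Lm}

\begin{proof}
We translate time so that $t_0=0$, and recall the classical Carleman estimates (see \cite{FI96}, \cite{FCGIP04} for this power of $t$ in the weight, and \cite{LRL} for the elliptic case). There is a smooth function $d$ on $\overline\Omega$, positive in $\Omega$ and zero on $\partial\Omega$, whose critical points all lie in $Q_0$. There are constants $\Lambda,s_0\geq1$ and $K_0>\max e^{\Lambda d}$ with the following property. For $s\geq s_0$ and $\tau\leq1$, set
$$\sigma(t)=\frac{s}{t^4(\tau-t)^4},\qquad E=\exp\big(\sigma(t)(e^{\Lambda d}-K_0)\big).$$
Then every smooth $y$ that vanishes on $\partial\Omega$ satisfies
\begin{equation}\label{Carleman}
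\iint E^2\big(\sigma^3|y|^2+\sigma|\nabla y|^2\big)\leq C\iint E^2|\mathcal Py|^2+C\iint_{J\times Q_0}E^2\sigma^3|y|^2,
\end{equation}
both for $\mathcal P=\partial_t+\nu\Delta$ and for $\mathcal P=\Delta$, with $C$ independent of $s$ and $\tau$. On the torus the same estimates hold, without any boundary condition. Note that $\sigma\geq s$, that $|\sigma'|\leq4\sigma^{5/4}$, and that $E\geq\rho:=e^{\sigma(1-K_0)}$.

Set $\Sigma=D\varphi$, $\zeta=\curl\varphi$ and $Y=\nabla\zeta$. Every second derivative of $\varphi$ is a combination of first derivatives of $\Sigma$, so $|Y|\leq C|\nabla\Sigma|$. The curl of \eqref{Adj} reads
$$-\partial_t\zeta-\nu\Delta\zeta=(\hat u\cdot\nabla)\zeta+\mathcal Q(\nabla\hat u,\Sigma),$$
where $\mathcal Q$ is bilinear with constant coefficients. Differentiating it, and using $\Delta\varphi=-\curl\zeta$, we get
\begin{equation}\label{Coupled}
|(\partial_t+\nu\Delta)Y|\leq C\big(|Y|+|\nabla Y|+|\Sigma|+|\nabla\Sigma|\big),\qquad|\Delta\Sigma|\leq C|\nabla Y|.
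\end{equation}

On the torus, let $\chi=1$. In a bounded domain, let $\chi=\chi_0(\sigma d)$, where $\chi_0$ vanishes near $0$ and equals $1$ on $[1,\infty)$. The derivatives of $\chi$ are supported in $\{\sigma d\leq1\}$, where $E\leq C\rho$, and $|\partial_t\chi|+|\nabla\chi|+|\Delta\chi|\leq C\sigma^2$. Apply the parabolic version of \eqref{Carleman} to $\chi Y$ and the elliptic version to $\chi\Sigma$, and add the results. For $s$ large, the terms that come from \eqref{Coupled} are absorbed by the left-hand side. Since $E^2\sigma^3$ is bounded, we obtain
\begin{equation}\label{Sum}
\iint E^2|\chi\Sigma|^2\leq C\,\mathcal O+C\int\sigma^4\rho^2\|\varphi\|_{H^3}^2\,dt,\qquad\mathcal O:=\|\Sigma\|^2_{L^2(J;H^1(Q_0))}.
\end{equation}
On the torus the last integral is absent. In both cases $\|\varphi\|_{H^1}\leq C\|\Sigma\|_{L^2}$, by the inequalities of Korn and Poincar\'e. On the torus we conclude at once that $\int\rho^2\|\varphi\|_{H^1}^2\leq C\mathcal O$.

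Let us prove the same bound in a bounded domain. The energy estimates for \eqref{Adj} and for its time derivative are
$$-\frac d{dt}\|\nabla\varphi\|_{L^2}^2+c\|\varphi\|_{H^2}^2\leq C\|\varphi\|_{H^1}^2,\qquad-\frac d{dt}\|\partial_t\varphi\|_{L^2}^2+c\|\partial_t\varphi\|_{H^1}^2\leq C\|\varphi\|_{H^2}^2.$$
Moreover $\|\partial_t\varphi\|_{L^2}\leq C\|\varphi\|_{H^2}$, and the regularity of the stationary Stokes system gives $\|\varphi\|_{H^3}\leq C\|\partial_t\varphi\|_{H^1}+C\|\varphi\|_{H^2}$. Multiply the energy estimates by $\sigma^a\rho^2$ and integrate by parts in time. For $j=1,2$ and any fixed $a$, we find
\begin{equation}\label{Reg}
\int\sigma^a\rho^2\|\varphi\|_{H^{j+1}}^2\leq C\int\sigma^{a+5/4}\rho^2\|\varphi\|_{H^j}^2.
\end{equation}
Let $\mathcal I=\int\sigma^8\rho^2\|\varphi\|_{H^1}^2\leq C\iint\sigma^8\rho^2|\Sigma|^2$. We split the last integral in two.

On $\{d\geq\sigma^{-3/4}\}$ we have $\chi=1$ and $E^2\geq e^{2\sigma^{1/4}}\rho^2\geq c\,\sigma^8\rho^2$. By \eqref{Sum} and \eqref{Reg}, this region contributes at most $C\mathcal O+Cs^{-1}\mathcal I$.

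The set $\{d<\sigma^{-3/4}\}$ lies in a strip of width $C\sigma^{-3/4}$ along $\partial\Omega$. By the trace inequality, the integral of $|\Sigma|^2$ over this strip is at most $C\sigma^{-3/4}\|\varphi\|_{H^1}\|\varphi\|_{H^2}$. By \eqref{Reg}, this region contributes at most
$$C\,\mathcal I^{1/2}\Big(\int\sigma^{13/2}\rho^2\|\varphi\|_{H^2}^2\Big)^{1/2}\leq Cs^{-1/8}\mathcal I.$$
We fix $s$ large, independently of $\tau$, and get $\mathcal I\leq C\mathcal O$.

To conclude in both cases, note that $\rho\geq e^{-C/\tau^8}$ on the middle third of $J$, and that $\|\varphi(0)\|_{L^2}\leq C\|\varphi(t)\|_{L^2}$ for $t\in J$.
\end{proof}

\subsection{Smooth fictitious controls}

\begin{Lm}\label{LmSmooth}
There exist $C,c>0$ with the following property. Let $[t_0,t_0+\tau]\subset[T/4,T]$ with $\tau\leq1$, let $0<\e\leq c\tau$, and let $z_0\in H$. Then there is a symmetric $S\in C_c^\infty((t_0,t_0+\tau)\times Q)$ such that the solution of \eqref{Lin} with $z(t_0)=z_0$ satisfies
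$$\|z(t_0+\tau)\|_{H^1}\leq\e\,e^{C/\tau^8}\|z_0\|_{L^2},\qquad\|S\|_{C^n}\leq C_n\,\e^{-n-3}e^{C/\tau^8}\|z_0\|_{L^2}\quad\forall n.$$
The support of $S(t,\cdot)$ lies in a fixed compact subset of $Q$.
\end{Lm}

\begin{proof}
Let $J=[t_0+\tau/4,t_0+\tau/2]$ and $t_1=t_0+3\tau/4$. Consider the solutions $\varphi$ of \eqref{Adj} on $[t_0,t_1]$ with $\varphi(t_1)\in H$. By parabolic smoothing, they are smooth for $t<t_1$, and their $C^3$ norm in $(t,x)$ for $t\leq t_1-\tau/8$ is at most $C\tau^{-C}\|\varphi(t_1)\|_{L^2}$.

By Lemma \ref{LmObs}, the energy estimate and the Hahn--Banach theorem, there is a linear form $S^0$ on the symmetric fields of $L^2(J;H^1(Q_0))$ such that
$$\|S^0\|\leq e^{C/\tau^8}\|z_0\|_{L^2},\qquad\langle S^0,D\varphi\rangle=\int z_0\cdot\varphi(t_0)\quad\text{for all such }\varphi.$$
We regard $S^0$ as a distribution supported in $J\times\overline{Q_0}$. Let $S=S^0*\vartheta_\e$, where $\vartheta_\e$ is an even space-time mollifier of radius $\e$. For $c$ small, $S$ has the required support, and it satisfies the stated bounds. Furthermore,
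$$\Big|\int z(t_1)\cdot\varphi(t_1)\Big|=|\langle S^0,D\varphi-D\varphi*\vartheta_\e\rangle|\leq C\e\,\tau^{-C}\|S^0\|\,\|\varphi(t_1)\|_{L^2}.$$
This bounds $z(t_1)$ in $L^2$. Since $S=0$ after $t_1$, we have $\|z(t_0+\tau)\|_{H^1}\leq C\tau^{-1/2}\|z(t_1)\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropLoc}]
We work on a sequence of shrinking time intervals, as in \cite{LR}. For $k\geq k_0$, let
$$\tau_k=k^{-2},\qquad\delta_k=e^{-k^{18}},\qquad\e_k=e^{-20k^{17}},\qquad t_{k_0}=T/4,\qquad t_{k+1}=t_k+\tau_k.$$
We take $k_0$ so large that $t_\infty=\lim t_k<T$. We apply no control on $[0,T/4]$. For $\eta$ small, the difference $y=u-\hat u$ then satisfies $\|y(t_{k_0})\|_{H^1}\leq\delta_{k_0}$.

Suppose that $y(t_k)\in V\cap H$ and $\|y(t_k)\|_{H^1}\leq\delta_k$. On $[t_k,t_{k+1}]$ we use the control $S_k$ given by Lemma \ref{LmSmooth} with $z_0=y(t_k)$ and $\e=\e_k$. The solution $z$ of \eqref{Lin} has norm at most
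$$a_k=\e_k^{-4}e^{Ck^{16}}\delta_k$$
in $C([t_k,t_{k+1}];V)\cap L^2(t_k,t_{k+1};H^2)$. The map $y\mapsto\dv(y\otimes y)$ is a bounded quadratic map from this space to $L^2$, uniformly in $k$. As $a_k$ is small, the contraction principle shows that $y$ exists on $[t_k,t_{k+1}]$ and differs from $z$ by at most $Ca_k^2$. Hence, if $k_0$ is large enough,
$$\|y(t_{k+1})\|_{H^1}\leq\e_ke^{Ck^{16}}\delta_k+Ca_k^2\leq\delta_{k+1},$$
where we used $(k+1)^{18}-k^{18}\leq19k^{17}$ for large $k$.

For each $n$, we have $\|S_k\|_{C^n}\leq C_n\exp(-k^{18}+C_nk^{17})\to0$. So $S=\sum_kS_k$ belongs to $C_c^\infty((0,T)\times Q)$. Since $\sum a_k<\infty$, extending $y$ by zero after $t_\infty$ gives a strong solution.
\end{proof}

\section{The periodic case}\label{SecTorus}

Here $\Omega=\TT^3$ and $\nu\geq0$. Let $G$ be the even solution of $\Delta G=\delta_0-1$ with zero mean. It is analytic away from $0$. Let $\PP g=g-\nabla\dv(G*g)$ be the Leray projector, and set
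$$\G=\Big\{g\in C_c^\infty(Q)^3\ \Big|\ \Pi\int g=0\Big\}.$$
We call a smooth force \emph{admissible} if it is compactly supported in the open time interval under consideration, and in $Q$, and if $\Pi\int f\,dx=0$ at all times. By \eqref{Momentum}, the last condition means that $\Pi\int u$ is constant. An admissible force is balanced when its total torque is zero.

Let $c$ be a constant horizontal vector, and let $g(t,\cdot)\in\G$ be smooth and compactly supported in time. Recall that $(u\cdot\nabla)u=\curl u\times u+\nabla|u|^2/2$. It follows that
\begin{equation}\label{Potential}
u=c+\PP g\quad\text{solves \eqref{NS} with the admissible force}\quad f=\partial_tg+\curl g\times u-\nu\Delta g.
\end{equation}
These flows are irrotational outside $Q$, and they go from $c$ to $c$. We use them in two ways.

\subsection{Return trajectories with a given torque}

\begin{Lm}\label{LmTorque}
For every open time interval and every $m\in\RR$, there is a smooth solution of \eqref{NS} that equals $c$ near both ends of the interval, and whose force is admissible with total torque $m$.
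\end{Lm}

\begin{proof}
In \eqref{Potential}, take $a(t)g(x)$, with $g\in\G$, $a$ compactly supported and $\int a\,dt=0$. The terms that are linear in $a$ have zero integral in time. So the total torque is $\Theta(g)\int a^2\,dt$, where
$$\Theta(g)=\int_Qr\cdot(\curl g\times\PP g).$$
It is enough to show that $\Theta$ takes both signs.

Set $\varrho=\dv g$ and $\theta=G*\varrho$, so that $\PP g=g-\nabla\theta$. As $\nabla r$ is antisymmetric,
$$\int r\cdot(\curl g\times g)=-\int\varrho\,r\cdot g,\qquad\curl(\nabla\theta\times r)=-\varrho\,r+\nabla(r\cdot\nabla\theta).$$
Integrating by parts, we get $\Theta(g)=\int_Q\varrho\,r\cdot\nabla\theta$. The reflection $x_1\mapsto-x_1$ preserves $\G$ and changes the sign of $\Theta$. It remains to check that $\Theta$ is not identically zero.

If $g$ and $g'$ have disjoint supports, then, with $G$ viewed as a periodic function on $\RR^3$,
$$\Theta(g+g')-\Theta(g)-\Theta(g')=\iint\varrho(x)\varrho'(y)\,(r\cdot\nabla G)(x-y)\,dx\,dy.$$
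We can take $g=(\partial_i\chi)e_j$ for any $\chi\in C_c^\infty(Q)$, and then $\varrho=\partial_i\partial_j\chi$. The same goes for $g'$. So, if $\Theta\equiv0$, all the fourth derivatives of $r\cdot\nabla G$ vanish on a non-empty open set. By analyticity, $r\cdot\nabla G$ is then a polynomial on $\RR^3\setminus\mathbb Z^3$. This is impossible: $G$ has a Newtonian singularity at the lattice point $e_1$ and $r(e_1)\neq0$, so $r\cdot\nabla G$ is unbounded near $e_1$.
\end{proof}

\subsection{Return trajectories that sweep the torus}

The next two statements adapt the arguments of \cite{Coron96,Glass} to admissible forces.

\begin{Lm}\label{LmSweep}
There exist $g\in C_c^\infty((0,1)\times Q)^3$ with $g(t,\cdot)\in\G$, an open cover $O_1,\dots,O_n$ of $\TT^3$ and closed intervals $I_j\subset(0,1)$ of positive length, such that the flow $\Phi_t$ of $\bar u=\PP g$ satisfies
$$\Phi_t(\overline{O_j})\subset Q\qquad\forall t\in I_j.$$
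\end{Lm}

\begin{proof}
Let $x\notin Q$. For $g\in\G$ we have $\PP g(x)=-\int\nabla^2G(x-y)g(y)\,dy$. If a vector $e\neq0$ were orthogonal to all these vectors, $y\mapsto\nabla\partial_eG(x-y)$ would be constant on $Q$. It would then be constant on $\TT^3\setminus\{x\}$, which contradicts the singularity of $G$. So the vectors $\PP g(x)$ span $\RR^3$.

Consider the group generated by the flows of the fields $\PP g$, $g\in\G$. By the above, an orbit that avoids $Q$ is open. The union of the orbits that meet $Q$ is open too. As $\TT^3$ is connected, every orbit meets $Q$. By compactness, there are an open cover $(O_j)$ and elements $\Psi_j$ of the group with $\Psi_j(\overline{O_j})\subset Q$.

For each $j$ in turn, we run the flows that make up $\Psi_j$, wait during an interval $I_j$, and run the same flows backwards. Each flow is switched on and off by a smooth factor in time.
\end{proof}

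\begin{Prop}\label{PropEuler}
Let $v_0$ be smooth and divergence-free, and let $c=\Pi\int v_0$. For all small $\e>0$, the Euler equations have a smooth solution $U$ on $[0,1]$, with an admissible force, such that
$$U(0)=\e v_0,\qquad U(t)=\e c\ \text{ for $t$ close to }1,\qquad\sup_t\|U-\bar u\|_{H^5}\leq C\e.$$
\end{Prop}

\begin{proof}
We use the impulse formulation of the Euler equations \cite{Oseledets}, and erase each piece of the impulse while it lies in $Q$. Let $(\chi_j)$ be a partition of unity subordinate to $(O_j)$. Let $a_j(t)$ be smooth, equal to $1$ before $I_j$ and to $0$ after $I_j$. Fix $\chi\in C_c^\infty(Q)$ with $\int\chi=1$. Consider the system
\begin{equation}\label{Impulse}
\left\{\begin{aligned}
&\partial_tm_j+\curl m_j\times U+\nabla(U\cdot m_j)=0,\qquad m_j(0)=\e\chi_j(v_0-c),\\
&U=\e c+\PP(m+z),\qquad m=\sum_ja_jm_j,\qquad z=g-\chi\,\Pi\int m.
\end{aligned}\right.
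\end{equation}
The first line says that $m_j$ is transported by $U$ as a one-form. Set $\zeta_j=\curl m_j$ and $M_j=\int m_j$. Since $\PP m_j=\curl(-\Delta)^{-1}\zeta_j+M_j$, the field $U$ is determined by these quantities, which obey the closed system
$$\partial_t\zeta_j+(U\cdot\nabla)\zeta_j=(\zeta_j\cdot\nabla)U,\qquad M_j'=-\int\zeta_j\times U.$$

This system is solved locally in time in the same way as the vorticity form of the Euler equations. Indeed, the quantity $Z=\sum_j(\|\zeta_j\|_{H^4}+|M_j|)$ satisfies
$$\|U-\bar u\|_{H^5}\leq C(\e+Z),\qquad Z'\leq C(1+Z)Z,\qquad Z(0)\leq C\e.$$
For small $\e$ the solution therefore exists on $[0,1]$, with $Z\leq C\e$. It is smooth, because the higher Sobolev norms satisfy the usual tame estimates, which are linear once $Z$ is bounded. We then recover the $m_j$ from the linear transport equations in \eqref{Impulse}.

We have $U(0)=\e v_0$ and $\Pi\int U=\e c$ at all times. As $\curl U=\curl m+\curl z$, the field $U$ solves the Euler equations with the force
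$$f=\partial_tz+\curl z\times U+\sum_ja_j'm_j.$$
For small $\e$, the flow of $U$ is uniformly close to that of $\bar u$, so $m_j(t)$ is supported in $Q$ for $t\in I_j$. Hence $f$ is supported in a compact subset of $Q$.

Near $t=1$ we have $m=z=0$, so $U=\e c$ and $f=0$. Near $t=0$ we have $g=0$ and $a_j=1$. Since $\int\curl U\times U=0$, the vector $y=\Pi\int m$ then satisfies
$$y'=-\Pi\int\curl(\chi y)\times U,\qquad y(0)=0.$$
So $y$, $z$ and $f$ vanish near $t=0$, and $f$ is admissible.
\end{proof}

\subsection{Proofs of the global results}

\begin{proof}[Proof of Theorem \ref{ThEuler}]
Let $c=\Pi\int u_0$, and take $U$ from Proposition \ref{PropEuler} with $v_0=u_0$ and $\e<T/3$. Then $\e^{-1}U(t/\e)$ goes from $u_0$ to $c$ on $[0,\e]$. The Euler equations are invariant under $u(t)\mapsto-u(T-t)$. The same construction with $v_0=-u_T$ thus gives a solution that goes from $c$ to $u_T$ on $[T-\e,T]$.

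Both forces are admissible. On $(\e,T-\e)$ we insert the solution of Lemma \ref{LmTorque} whose total torque is opposite to the sum of theirs. The resulting force is balanced, and Theorem \ref{ThReduction} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThNS}]
After a short time without control, the state is smooth, so we may assume that $u_0$ is smooth. Let $c=\Pi\int u_0$. Let $U$ and its force $f$ be given by Proposition \ref{PropEuler} with $v_0=u_0$. Let $\tilde U$ solve the Navier--Stokes equations with viscosity $\e\nu$, initial value $U(0)$ and the admissible force $f-\e\nu\Delta g$.

Since $\Delta\bar u-\Delta g$ is a gradient, the difference $\tilde U-U$ solves the usual difference equation with the source $\e\nu\Delta(U-\bar u)$. This source is $O(\e^2)$ in $H^3$, and $U$ is bounded in $H^5$. The $H^3$ energy estimate shows that, for small $\e$, $\tilde U$ exists on $[0,1]$ and $\|\tilde U-U\|_{H^3}\leq C\e^2$. By \eqref{Momentum}, $\tilde U$ and $U$ have the same mean.

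The field $u(t)=\e^{-1}\tilde U(t/\e)$ solves \eqref{NS} with viscosity $\nu$ and an admissible force, and
$$u(0)=u_0,\qquad\|u(\e)-c\|_{H^3}\leq C\e,\qquad\int u(\e)=c.$$
The same argument applies to the reversed Euler solution $-U(1-t)$ built from $v_0=-\hat u(3T/4)$, with $g$ replaced by $-g(1-t)$. It leads, in time $\e$, from $c$ to a state that is $O(\e)$-close to $\hat u(3T/4)$ in $H^3$ and has the same mean.

For small $\e$ we can now put five pieces end to end:
\begin{enumerate}
\item on $[0,\e]$, we go from $u_0$ to a state close to $c$;
\item on $[\e,\e+T/4]$, we reach $c$ exactly, by Proposition \ref{PropLoc} applied to the constant trajectory $c$;
\item on $[\e+T/4,3T/4-\e]$, we go from $c$ to $c$, by Lemma \ref{LmTorque};
\item on $[3T/4-\e,3T/4]$, we go from $c$ to a state close to $\hat u(3T/4)$;
\item on $[3T/4,T]$, we reach $\hat u(T)$ exactly, by Proposition \ref{PropLoc}.
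\end{enumerate}
All the forces are admissible. The third piece has no influence on the others, so we can choose it last, in such a way that the total torque is zero. We obtain a smooth solution with a balanced force, and we apply Theorem \ref{ThReduction}.
\end{proof}

\begin{Rq}
If $u_0$ is only in $L^2$, any Leray solution issued from $u_0$ belongs to $V$ at almost every time. Applying Theorem \ref{ThNS} from such a time, we get a weak solution that reaches $\hat u(T)$.
\end{Rq}

\section{Large controls in a bounded domain}\label{SecWall}

We now prove Theorem \ref{ThDomain}(ii). The given force need not be balanced. We compensate for this with the pressure that an oscillating potential flow exerts on the wall. The averaging argument is of the type introduced by Agrachev and Sarychev \cite{AS}.

\subsection{Forces transmitted to the wall}

Let $\G$ be as in Section \ref{SecTorus}. For $g\in\G$, let $W=\PP g=g-\nabla\theta$ be its Leray projection in $\Omega$, so that $\Delta\theta=\dv g$ and $\partial_n\theta=0$. The field
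$$\Gamma(g):=\curl g\times W=\dv(W\otimes W)-\tfrac12\nabla|W|^2$$
is compactly supported in $Q$. It defines a linear form on $\K$:
$$\gamma_g(K):=\int_\Omega K\cdot\Gamma(g)=-\frac12\int_{\partial\Omega}|\nabla\theta|^2\,K\cdot n.$$

\begin{Lm}\label{LmWall}
If $\Omega$ is not a solid of revolution with vertical axis, the convex cone generated by the $\gamma_g$, $g\in\G$, is the whole dual space $\K^*$.
\end{Lm}

\begin{proof}
Otherwise there is a non-zero $K\in\K$ such that
\begin{equation}\label{Sign}
\int_{\partial\Omega}|\nabla_{\rm tan}\theta|^2\,K\cdot n\leq0\qquad\forall g\in\G.
\end{equation}
The field $K$ generates horizontal translations or rotations about a vertical axis. So it is not everywhere tangent to $\partial\Omega$. Since $\int_{\partial\Omega}K\cdot n=0$, we have $K\cdot n>0$ on some open disc of $\partial\Omega$.

Let us find the closure in $H^1(\partial\Omega)$ of the space of traces of the functions $\theta$, constants included. Let $\varsigma\in H^{-1}(\partial\Omega)$ annihilate this space. Then $\varsigma=\partial_n\phi$ for a harmonic function $\phi$, and Green's formula gives
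$$0=\langle\varsigma,\theta\rangle=\int_\Omega g\cdot\nabla\phi\qquad\forall g\in\G.$$
So $\nabla\phi$ is a constant horizontal vector on $Q$, hence on $\Omega$ by analyticity. Thus $\varsigma$ is a combination of $n_1$ and $n_2$, and the closure has codimension at most two. It therefore contains a non-zero function supported in the disc. This contradicts \eqref{Sign}, which passes to the closure.
\end{proof}

\subsection{Proof of Theorem \ref{ThDomain}(ii)}

Choose $T_1<T_2<T$ such that $f=0$ after $T_1$. Then $u$ is a free trajectory on $[T_2,T]$. By part (i), it is enough to come arbitrarily close to $u(T_2)$ in $V$ with forces of the form \eqref{One}. By the stability of strong solutions, we may assume that $f\in C_c^\infty((0,T_1)\times\omega)^3$.

Using a partition of unity, write $f$ as a finite sum of forces $f^j$, each supported in a cube $Q_j$ with closure in $\omega$. Lemma \ref{LmWall}, applied to $Q_j$, gives finitely many $g_i$ such that the forms $\gamma_{g_i}$ span $\K^*$ and $\sum c_i\gamma_{g_i}=0$ with all $c_i>0$. Choose smooth functions $y_i(t)$, supported in the time support of $f$, such that $f^j+\sum y_i\Gamma(g_i)\perp\K$. Let $\chi\in C_c^\infty(0,T_1)$ be equal to $1$ on that support. For a large constant $R_0$, the functions $a_i=\chi\,(2R_0c_i+2y_i)^{1/2}$ are smooth, and
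$$f^j+\frac12\sum_ia_i^2\,\Gamma(g_i)\perp\K.$$

We number the pairs $(a_i,g_i)$ of all the cubes consecutively from $i=1$, and set
$$f_\lambda=f+\frac12\sum_ia_i^2\,\Gamma(g_i)+\partial_t\sum_ia_i(t)\cos(i\lambda t)\,g_i.$$
This is a sum of balanced forces, one for each cube. Indeed, the terms of the last sum have no horizontal resultant because $g_i\in\G$, and no total torque because they are time derivatives. Let $u_\lambda$ be the strong solution with the force $f_\lambda$ and the initial value $u(0)$. We claim that, as $\lambda\to\infty$,
\begin{equation}\label{Claim}
u_\lambda\text{ exists on }[0,T_2]\qquad\text{and}\qquad u_\lambda(T_2)\to u(T_2)\text{ in }V.
\end{equation}
The theorem follows from \eqref{Claim}, by applying Theorem \ref{ThReduction} in each cube in turn.

To prove \eqref{Claim}, we use that the Stokes operator $A$ generates a bounded analytic semigroup on the solenoidal fields of $L^8$, and that
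\begin{equation}\label{Semigroup}
\|e^{-\nu tA}\PP\dv R\|_{L^8}\leq Ct^{-11/16}\|R\|_{L^4},
\end{equation}
see \cite{Giga,GM}. We have $u_\lambda=u$ up to some time $t_0>0$ independent of $\lambda$, and $u$ is smooth after $t_0$.

Set $W_i=\PP g_i$ and $Z_\lambda=\sum_ia_i\cos(i\lambda t)W_i$. Let $Y_\lambda$ solve $\partial_tY_\lambda+\nu AY_\lambda=\partial_tZ_\lambda$ with $Y_\lambda(0)=0$. For one term $a(t)e^{\mathrm i\lambda t}W$ of $Z_\lambda$, where $\mathrm i^2=-1$, an integration by parts shows that the contribution to $Z_\lambda-Y_\lambda$ is
$$\Big(a(t)e^{\mathrm i\lambda t}-\int_0^ta'(s)e^{\mathrm i\lambda s}e^{-\nu(t-s)A}\,ds\Big)\,\nu A(\mathrm i\lambda+\nu A)^{-1}W.$$
The operators $\nu A(\mathrm i\lambda+\nu A)^{-1}$ are uniformly bounded and tend strongly to zero. Hence $Y_\lambda-Z_\lambda\to0$ in $C([0,T_2];L^8)$.

The field $z=u_\lambda-u-Y_\lambda$ vanishes at $t_0$. With $b=u+Y_\lambda$, it solves
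$$\partial_tz+\nu Az+\PP\dv(b\otimes z+z\otimes b+z\otimes z)=-\PP\dv R_\lambda,$$
$$R_\lambda=u\otimes Y_\lambda+Y_\lambda\otimes u+Y_\lambda\otimes Y_\lambda-\frac12\sum_ia_i^2\,W_i\otimes W_i.$$
Up to an error that tends to zero in $C([t_0,T_2];L^4)$, the field $R_\lambda$ is a finite sum of terms $\cos(k\lambda t)R_k(t)$, with $k\geq1$ and $R_k$ smooth and independent of $\lambda$. By \eqref{Semigroup} and the Riemann--Lebesgue lemma, its Duhamel integral tends to zero in $C([t_0,T_2];L^8)$. As $b$ is bounded in this space, we have, as long as $u_\lambda$ exists,
$$\|z(t)\|_{L^8}\leq o(1)+C\int_{t_0}^t(t-s)^{-11/16}\big(\|z(s)\|_{L^8}+\|z(s)\|_{L^8}^2\big)\,ds.$$
The singular Gronwall lemma and a continuity argument give $\|z\|_{L^8}=o(1)$, uniformly in time. By Serrin's criterion, $u_\lambda$ exists on $[0,T_2]$.

On $[T_1,T_2]$ we have $Z_\lambda=0$, so $u_\lambda\to u$ in $L^8$, uniformly in time. There the $u_\lambda$ are free trajectories bounded in $L^8$, so $u_\lambda(T_2)$ is bounded in $H^2$ by parabolic smoothing. Interpolation gives \eqref{Claim}. \qed

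\section{Further questions}\label{SecQ}

\subsection{The no-slip condition}

Theorem \ref{ThDomain}(ii) does not say which trajectories can be reached, and we prove no global result in bounded domains. It shows that, for strong solutions and under its assumption on $\Omega$, J.-L.~Lions' question of small-time global controllability has the same answer with one component as with three.

Solids of revolution with vertical axis are excluded because the pressure on their wall has no torque about the axis, so that Lemma \ref{LmWall} fails. Part (i) holds in these domains, where viscous friction transmits small torques. We do not know whether part (ii) does.

\subsection{Size of the control}

The frequencies in Section \ref{SecRed} are very large, and we get no useful bound on $h$. Already in the first step of the local problem, a stress of size $\delta$ is produced by a perturbation of size $\delta^{1/2}$. This can be compared with the exponent $1/3$ in the estimate of \cite{Zhang} for a cubic coupling. It would be interesting to find the optimal dependence of the cost on the data and on $T$.

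\subsection{Other directions for the force}

One may replace $e_3$ by a given non-vanishing vector field. The fields $e_1,e_2,r$ are exactly a basis of the Killing fields orthogonal to $e_3$, and a general direction field is orthogonal to no non-zero Killing field. This suggests that, for such a direction, Theorem \ref{ThReduction} holds with no condition at all on $f$. We have not proved this.

\end{document}
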